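\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\g}{\mathsf{g}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Holomorphic 1-forms with unstable zeros]{Holomorphic 1-forms with unstable zeros on varieties of general type}
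\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a morphism from a smooth projective variety of general type to an elliptic curve which is a $C^\infty$-limit of submersions. Every K\"ahler metric on this variety is a $C^\infty$-limit of Riemannian metrics that have a harmonic 1-form without zeros. Thus the zeros given by the theorem of Popa and Schnell can be removed by arbitrarily small perturbations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Positivity of the canonical bundle forces holomorphic 1-forms to vanish somewhere. For varieties of general type, this is the following result of Popa and Schnell.

\begin{theorem}[\cite{PS}]\label{PS}
Let $X$ be a smooth complex projective variety of general type. Then every holomorphic 1-form on $X$ has a zero. In particular, no morphism from $X$ to a positive-dimensional abelian variety is a submersion, and every real 1-form which is harmonic for a K\"ahler metric on $X$ has a zero.
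\end{theorem}

Assuming good minimal models, Church \cite{Church} and Hao, Wang and Zhang \cite{HWZ} used the work of Popa and Schnell to describe the birational geometry of varieties with a holomorphic 1-form without zeros. Pietig \cite{Pietig} extended these results to K\"ahler manifolds. He suggested that a topological hypothesis might already suffice.

\begin{question}[{\cite[Sec.~1]{Pietig}}]\label{question}
Let $X$ be a compact connected K\"ahler manifold with a good minimal model and a submersion to $(S^1)^{2g}$. Does the general fiber of the Iitaka fibration have an image of dimension at least $g$ in $\mathrm{Alb}(X)$?
\end{question}

Whether a variety of general type can fiber over the circle was asked in \cite{SW} and \cite{CKSW}. Both questions go back to Kotschick's conjecture \cite{Kotschick} that a compact K\"ahler manifold which fibers over the circle has a holomorphic 1-form without zeros. The conjecture is true up to dimension three \cite{Schreieder,HS,Pietig3}. Counterexamples were found by Schreieder and Wang \cite{SW}, and in the following form by Corr\^ea, Koll\'ar, Schreieder and Wang.

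\begin{theorem}[\cite{CKSW}]\label{CKSW}
There is a non-smooth morphism from a smooth projective fivefold to an elliptic curve which is homotopic to a submersion.
\end{theorem}

These examples are birational to products with an elliptic curve, so they leave Question \ref{question} open. Moreover, their critical points are stable: no submersion is close to the given morphism, see Remark \ref{stable}.

One could therefore still hope that the zeros in Theorem \ref{PS} have a differential-topological cause, or at least that they survive small perturbations. Our main results show that even this fails.

\begin{theorem}\label{main}
There are a smooth complex projective variety $X$ of general type, a morphism $f\colon X\to E$ to an elliptic curve, and $C^\infty$-submersions $f_k\colon X\to E$ such that
\[
f_k\longrightarrow f\qquad\text{in the $C^\infty$-topology.}
\]
One can arrange that $f_k=f$ outside any given neighborhood of the critical locus of $f$.
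\end{theorem}

\begin{theorem}\label{harmonic}
The morphism $f\colon X\to E$ in Theorem \ref{main} can be chosen with the following property. For every K\"ahler metric $\g$ on $X$ and every non-zero class $\beta\in f^*H^1(E,\R)$, there are Riemannian metrics $\g_k\to\g$ in the $C^\infty$-topology such that the $\g_k$-harmonic representative of $\beta$ has no zeros.
\end{theorem}

\begin{corollary}\label{corollary}
For every $g>0$ there is a smooth projective variety of general type with a morphism to a $g$-dimensional abelian variety which is a $C^\infty$-limit of submersions. In particular, Question \ref{question} has a negative answer for every $g$, even if one requires submersions that converge to a holomorphic map.
\end{corollary}

\begin{remark}\label{stable}
An isolated zero of a holomorphic 1-form has non-zero index, so it is stable. In Theorem \ref{CKSW}, the critical locus consists of elliptic curves, and the vanishing cycles form an acyclic local system on it. This local system becomes trivial on a finite \'etale cover of a small neighborhood of the critical locus, and it is then no longer acyclic. Hence every $C^1$-small perturbation still has critical points.
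\end{remark}

\begin{remark}
By Calabi's theorem \cite{Calabi}, a closed 1-form without zeros on a closed manifold is harmonic for some metric. The content of Theorem \ref{harmonic} is that the metric can be taken arbitrarily close to a prescribed K\"ahler metric.
\end{remark}

\begin{remark}
Our varieties have large dimension and are not minimal. We do not know whether Theorem \ref{main} can hold with $\mathcal K_X$ ample, and we do not settle Kotschick's conjecture in dimension four.
\end{remark}

\subsection{Outline of the argument}
The proof has four steps.

First, for $p=2$ and $p=3$, we construct a fourfold of general type with a holomorphic 1-form whose vanishing cohomology is annihilated by $p$. It is a resolution of a quotient of a product of curves. Quotients of this kind with $\chi(\mathcal K)=0$ were studied by Ein and Lazarsfeld \cite{EL} and by Chen, Debarre and Jiang \cite{CDJ}. Twisting vanishing cycles along elliptic curves, and combining coprime orders to make them acyclic over $\Z$, are ideas of \cite{CK,SW,CKSW}.

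Second, we take the product of four such fourfolds with a surface $T$. Over four different points of $T$, we blow up rational surfaces containing the elliptic curves of zeros. This makes the zero locus simply connected. Over each point of $T$ three factors are unchanged, so the vanishing cohomology remains zero. The h-cobordism theorem, which \cite{CKSW} applies near whole fibers, now removes the zeros within any neighborhood of the zero locus.

Third, we make this modification small. Suppose that a primitive $\varphi$ of the 1-form could be flattened, so that it is constant on a neighborhood of its critical locus. Inside that neighborhood we could multiply the modification by an arbitrarily small constant. Flattening is not a $C^2$-small change, because $\varphi$ has a non-zero Hessian. However, the flattened function is the fiberwise critical value of a $C^\infty$-small perturbation on a product with auxiliary varieties. This is an application of the method of generating functions, cf.~\cite{Sikorav}.

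Fourth, we treat the real forms $\re(e^{-i\theta}df)$ for all $\theta$ at once, and we adjust the metric.

\subsection{Conventions and notation}
Varieties are defined over $\C$ and carry the analytic topology. Submersions are meant in the $C^\infty$ sense. Convergence is uniform convergence of all derivatives on compact sets. We omit pullbacks from the factors of a product, and we write $Z(\omega)$ for the reduced zero locus of $\omega$.

We fix an elliptic curve $E=\C/\Lambda$ with its 1-form $du$. For $d\geq2$, let $\Gamma_d\to E$ be a cyclic cover obtained by taking a $d$-th root of a reduced divisor of degree $d$. The curve $\Gamma_d$ has genus at least two. Near a ramification point the cover is $u=z^d$, and $\mu_d$ acts by multiplication on $z$. We also fix a smooth quintic surface $T\subset\PP^3$. It is simply connected and of general type. On every product below, $\Gamma_d$ carries the form $du$ and $T$ carries the zero form.

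\section{Preliminaries}\label{prelim}
Let $W$ be a smooth projective variety, let $\omega$ be a holomorphic 1-form on $W$, and set $Z:=Z(\omega)$. Local primitives of $\omega$ are locally constant on $Z$. Hence $\omega=dF$ near $Z$ for a holomorphic function $F$ with $F|_Z=0$. For $\theta\in\R$ we put
\[
\varphi_\theta:=\re(e^{-i\theta}F),\qquad \varphi:=\varphi_0 .
\]

\subsection{Vanishing cohomology}
The complex of sheaves
\[
\Phi_\omega:=\bigl(R\Gamma_{\{\varphi\geq0\}}\Z\bigr)\big|_{\{\varphi=0\}}
\]
is supported on $Z$. Up to a shift, its stalks are the reduced cohomology groups of the Milnor fibers of $F$. We call $\HH(W,\omega):=H^*(Z,\Phi_\omega)$ the \emph{vanishing cohomology} of $\omega$.

\begin{definition}\label{admissible}
The pair $(W,\omega)$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=(\roman*)]
\item Every connected component of $Z$ is simply connected.
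\item $\HH(W,\omega)=0$.
\item The Hessian of $F$ has rank at least $3$ at every point of $Z$.
\item $F$ is a section of $\II_Z^2$, where $\II_Z$ is the ideal sheaf of $Z$.
\end{enumerate}
\end{definition}

\subsection{Neighborhoods of the zero locus}
Choose a very ample line bundle $\mathcal L$, sections $s_l$ generating $\mathcal L$, and sections $\sigma_j$ generating $\II_Z\otimes\mathcal L$. Let
\[
q=(q_1,\ldots,q_m)\colon W\longrightarrow\R^m
\]
consist of the real and imaginary parts of the functions $\sigma_j\bar s_l/\sum_r|s_r|^2$. Then
\[
\tau:=|q|^2=\sum\nolimits_j|\sigma_j|^2\Big/\sum\nolimits_r|s_r|^2
\]
is real analytic with zero set $Z$. If $F\in\II_Z^2$, a partition of unity gives real functions $a_{ij}$, smooth in $(x,\theta)$, such that near $Z$
\begin{equation}\label{quadratic}
\varphi_\theta(x)=\sum\nolimits_{i,j}a_{ij}(x,\theta)\,q_i(x)q_j(x).
\end{equation}
The next lemma is a variant of an argument of Milnor \cite[Sec.~4]{Milnor}.

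\begin{lemma}\label{milnor}
There is a neighborhood $U$ of $Z$ such that the following hold on $U\setminus Z$ for all $\theta$.
\begin{enumerate}[label=(\roman*)]
\item The forms $d\tau$ and $d\varphi_\theta$ are linearly independent along $\{\varphi_\theta=0\}$.
\item If $w$ is a smooth, positive, non-decreasing function, then $w(\tau)\varphi_\theta$ has no critical points.
\end{enumerate}
\end{lemma}
\begin{proof}
By the curve selection lemma for semianalytic sets, $d\tau\neq0$ on $U\setminus Z$ if $U$ is small. Both assertions then follow from the implication
\begin{equation}\label{sign}
x\in U\setminus Z,\quad d\varphi_\theta(x)=\lambda\,d\tau(x)\quad\Longrightarrow\quad\lambda\varphi_\theta(x)>0 .
\end{equation}
Suppose that \eqref{sign} fails for every $U$. The pairs $(x,\theta)$ violating it form a semianalytic set. So there is a real analytic arc $(\gamma(s),\theta(s))$ with $\gamma(0)\in Z$ that violates \eqref{sign} for $s>0$. The corresponding numbers $\lambda=\lambda(s)$ are non-zero, since $\gamma(s)\notin Z$.

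Locally, $\tau$ is a positive multiple of $\sum|\sigma_j|^2$. Therefore
\[
\partial\tau(\gamma')=c\,s^{2n-1}(1+O(s))
\]
with $n\geq1$ and real $c>0$. Comparing $(1,0)$-parts gives $e^{-i\theta}(F\circ\gamma)'=2\lambda\,\partial\tau(\gamma')$. Thus $F\circ\gamma$ vanishes to some finite order $l\geq1$ at $0$, and
\[
\lambda e^{-i\theta}F(\gamma(s))=\frac{2c\lambda^2}{l}\,s^{2n}(1+O(s)).
\]
The right hand side has positive real part for small $s>0$, a contradiction.
\end{proof}

\subsection{Removing zeros locally}
We use the relative h-cobordism theorem \cite[Essay~I, \S1]{KS}: for a compact simply connected smooth h-cobordism of dimension at least six between manifolds with boundary, a product structure along the sides extends to the whole cobordism.

\begin{proposition}\label{local}
Let $(W,\omega)$ be admissible, let $I\subset\R$ be a compact interval, and let $U'\subset U$ be a neighborhood of $Z$. Then there is a smooth family of functions $\varphi'_\theta\colon U\to\R$, $\theta\in I$, without critical points, such that $\varphi'_\theta=\varphi_\theta$ outside a fixed compact subset of $U'$.
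\end{proposition}
\begin{proof}
We may assume $0\in I$. Choose $r>0$ with $\{\tau\leq r\}\subset U'$. By Lemma \ref{milnor}, there is $\delta>0$ such that $d\tau$ and $d\varphi_\theta$ are independent on $\{\tau=r,\ |\varphi_\theta|\leq\delta\}$ for all $\theta$. Put
\[
N_\theta:=\{\tau\leq r,\ |\varphi_\theta|\leq\delta\},\qquad N:=N_0,\qquad N^\pm:=N\cap\{\varphi=\pm\delta\}.
\]
Then $N$ is a cobordism from $N^-$ to $N^+$, and $\varphi$ gives a product structure along its sides.

The map $\varphi\colon N\to[-\delta,\delta]$ is a fiber bundle away from $0$, and so is the map $\tau\colon N\cap\{\varphi=0\}\to[0,r]$. Since compact semianalytic pairs can be triangulated, the inclusions $Z\subset N\cap\{\varphi=0\}\subset N$ are homotopy equivalences. In particular, the components of $N$ are simply connected. By proper base change along $\varphi$ we also have
\[
H^*(N,N^-;\Z)\cong H^*\bigl(N,R\Gamma_{\{\varphi\geq0\}}\Z\bigr)\cong\HH(W,\omega)=0 .
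\]

Along $Z$, the Hessian of $\varphi$ has at least three positive and three negative eigenvalues. Hence a $C^2$-small perturbation of $\varphi$ near $Z$ is a Morse function all of whose critical points have index and coindex at least three. So $N^\pm\subset N$ induce isomorphisms on $\pi_0$ and $\pi_1$. By duality and Whitehead's theorem, each component of $N$ is a simply connected h-cobordism of dimension at least six. It is therefore a product. Using uniqueness of collars, we obtain a function $\varphi'$ on $N$ without critical points which equals $\varphi$ near $\partial N$.

Choose a compactly supported time-dependent vector field $\eta_\theta$ on $U$ such that $\partial_\theta\varphi_\theta+\eta_\theta\varphi_\theta=0$ near $\partial N_\theta$, and $\eta_\theta\tau=0$ near $\partial N_\theta\cap\{\tau=r\}$. Its flow $\psi_\theta$ maps $N$ onto $N_\theta$, and $\varphi_\theta\circ\psi_\theta=\varphi$ near $\partial N$. Define $\varphi'_\theta:=\varphi'\circ\psi_\theta^{-1}$ on $N_\theta$, and $\varphi'_\theta:=\varphi_\theta$ elsewhere.
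\end{proof}

\section{Admissible 1-forms on varieties of general type}
The aim of this section is the following result.

\begin{theorem}\label{existence}
There are a smooth projective variety $W$ of general type and a morphism $f_W\colon W\to E$ such that $(W,f_W^*du)$ is admissible.
\end{theorem}

\subsection{Two fourfolds}
\begin{proposition}\label{fourfold}
Let $p\in\{2,3\}$, and let $\zeta_p:=e^{2\pi i/p}$. There are a smooth projective fourfold $Y$ of general type, a morphism $Y\to E$, and a disjoint union $V\subset Y$ of smooth rational surfaces, such that the pullback $\omega$ of $du$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Near $V$ we have $\omega=dF$ with $F|_V=0$.
\item $C:=Z(\omega)$ consists of one smooth elliptic curve on each component of $V$.
\item Near each point of $C$ there are coordinates $(x,a,z,s)$ in which
\[
F=xa+z^p,\qquad V=\{x=z=0\}.
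\]
\item On each component of $C$, the complex $\Phi_\omega$ is a shift of a local system with stalk $\Z[\zeta_p]$, and some loop acts by multiplication with $\zeta_p$.
\end{enumerate}
\end{proposition}

\begin{construction}\label{toric}
We write $(\alpha_1,\ldots,\alpha_4)$ for the diagonal matrix with entries $e^{2\pi i\alpha_j}$. Consider the following data.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
p&(d_1,d_2,d_3,d_4)&P&h_0&h_1\\\hline
2&(2,4,4,2)&\PP(2,1,1)&(\frac12,\frac14,\frac14,0)&(\frac12,\frac12,0,\frac12)\\
3&(3,3,3,3)&\PP(1,1,1)&(\frac13,\frac13,\frac13,0)&(0,\frac13,\frac23,\frac13)
\end{array}
\]
The group $H:=\langle h_0,h_1\rangle\subset\prod\mu_{d_j}$ acts on $\C^4$ with coordinates $(y_1,y_2,y_3,z)$. The functions $u_j:=y_j^{d_j}$, $j\leq3$, and $u_4:=z^p$ are invariant.

The map $[u_1:u_2:u_3]\colon P\to\PP^2$ is an $h_1$-invariant morphism, and $\C^3/\langle h_0\rangle$ is the affine cone over $P$ with respect to the pullback of $\OO_{\PP^2}(1)$. Choose a projective toric resolution
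\[
D\longrightarrow(P\times\C_z)/\langle h_1\rangle
\]
which is an isomorphism over the smooth locus. Let $\mathcal U$ be the total space of the pullback of $\OO_{\PP^2}(-1)$ to $D$. Then $\mathcal U\to\C^4/H$ is a projective toric resolution. It is thus the normalized blow-up of a monomial ideal. Replacing the generators by suitable equal powers, we may assume that they are monomials in $u_1,\ldots,u_4$.

Now set
\[
\overline Y:=(\Gamma_{d_1}\times\cdots\times\Gamma_{d_4})/H\longrightarrow E^4 .
\]
In the above monomials, substitute for $u_j$ the ideal of the branch divisor of $\Gamma_{d_j}\to E$ in the $j$-th factor. This gives an ideal sheaf on $\overline Y$. Let $Y$ be its normalized blow-up. The projective variety $Y$ is locally isomorphic to $\mathcal U$, hence smooth. We map it to $E$ by the sum $E^4\to E$.
\end{construction}

\begin{proof}[Proof of Proposition \ref{fourfold}]
For $p=3$, every non-trivial element of $H$ has exactly three non-zero entries. For $p=2$, the non-trivial elements are
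\begin{gather*}
(\tfrac12,\tfrac14,\tfrac14,0),\quad(0,\tfrac12,\tfrac12,0),\quad(\tfrac12,\tfrac34,\tfrac34,0),\quad(\tfrac12,\tfrac12,0,\tfrac12),\\
(0,\tfrac34,\tfrac14,\tfrac12),\quad(\tfrac12,0,\tfrac12,\tfrac12),\quad(0,\tfrac14,\tfrac34,\tfrac12).
\end{gather*}
In both cases there are no quasi-reflections, and the entries of each non-trivial element add up to at least $1$. By the Reid--Tai criterion \cite[(4.11)]{Reid}, $\overline Y$ has canonical singularities. Its canonical divisor is ample, so $Y$ is of general type.

Suppose that the $j$-th coordinate of a point of $E^4$ is not a branch point. Over this point, $Y$ is locally a product with a disc in the $j$-th factor, so $\omega$ has no zeros there. Over a neighborhood of each of the finitely many remaining points, $Y$ is identified with $\mathcal U$, and $\omega=dF$ with
\[
F=u_1+u_2+u_3+u_4=xa+z^p,\qquad a:=y_1^{d_1}+y_2^{d_2}+y_3^{d_3}.
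\]
Here $x$ is the fiber coordinate of $\mathcal U\to D$, and $a$ is viewed as a section of the dual line bundle. Differentiating by $x$ shows that all critical points lie over the curve $\widetilde C:=\{a=0\}\subset P$. This is a smooth curve of genus one which avoids the three coordinate points. Away from these points, $P$ is smooth and $\langle h_1\rangle$ acts freely on it. Therefore the critical locus is
\[
\{x=a=z=0\}\cong\widetilde C/\langle h_1\rangle .
\]
As the component of $V$ we take the strict transform of $(P\times\{0\})/\langle h_1\rangle$ in the zero section $D\subset\mathcal U$. It is a complete invariant divisor in the smooth toric variety $D$, hence a smooth rational surface. This proves (i), (ii) and (iii).

The term $xa$ contributes to $\Phi_\omega$ a shift of the orientation sheaf of the negative bundle of $\re(xa)$. Projection to the $x$-coordinate identifies this bundle with a complex line bundle, so it is oriented. The term $z^p$ contributes the reduced cohomology of $p$ points. This group is $\Z[\zeta_p]$, and $h_1$ permutes the points cyclically. Since $\widetilde C$ is connected, (iv) follows.
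\end{proof}

\subsection{Making the zero locus simply connected}
\begin{construction}\label{W}
For $i=1,\ldots,4$, let $(Y_i,\omega_i,V_i,C_i,F_i)$ be given by Proposition \ref{fourfold} for the primes $(p_1,p_2,p_3,p_4)=(2,3,2,3)$. Choose distinct points $t_1,\ldots,t_4\in T$. In $W_0:=T\times Y_1\times\cdots\times Y_4$, first blow up the submanifolds
\[
\{t_i\}\times C_i\times\prod\nolimits_{j\neq i}Y_j,\qquad i=1,\ldots,4,
\]
and then blow up the strict transforms of
\[
\{t_i\}\times V_i\times\prod\nolimits_{j\neq i}Y_j,\qquad i=1,\ldots,4.
\]
Denote the result by $\pi\colon W\to W_0$. Let $f_W\colon W\to E$ be the sum of the four morphisms $Y_i\to E$, and put $\omega:=f_W^*du=\pi^*(\omega_1+\cdots+\omega_4)$ and $Z:=Z(\omega)$.
\end{construction}

\begin{lemma}\label{charts}
The function $F=\pi^*(F_1+\cdots+F_4)$ is a section of $\II_Z^2$. Moreover, $\pi$ maps $Z$ onto
\[
K:=\Bigl(T\times\prod\nolimits_jC_j\Bigr)\ \cup\ \bigcup\nolimits_i\Bigl(\{t_i\}\times V_i\times\prod\nolimits_{j\neq i}C_j\Bigr),
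\]
and the fibers of $Z\to K$ are connected and simply connected.
\end{lemma}
\begin{proof}
Locally over $T$, at most one factor $Y_i$ is modified. The other factors satisfy $F_j\in\II_{C_j}^2$. So it suffices to study $F_i$ on the corresponding double blow-up of $T\times Y_i$. Let $t',t''$ be coordinates centered at $t_i$.

Near a point of $V_i\setminus C_i$, choose coordinates with $F_i=x$ and $V_i=\{x=z=0\}$. Only the blow-up of $\{t'=t''=x=z=0\}$ takes place here. In the $x$-chart, $F_i$ has no critical points. In the other charts $F_i=ex'$, where $e$ defines the exceptional divisor. The critical locus is $\{e=x'=0\}$. It has fibers $\PP^2$ over $V_i\setminus C_i$, and $F_i$ lies in the square of its ideal.

Near a point of $C_i$, use the coordinates of Proposition \ref{fourfold}(iii). After blowing up $\{t'=t''=x=a=z=0\}$, write $x=ex'$, $a=ea'$, $z=ez'$, where $e$ is the one of the five coordinates that defines the chart. Then
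\[
F_i=e^2y=(ex')(ea')+(ez')^p,\qquad y:=x'a'+e^{p-2}z'^p .
\]
The critical locus is $\{e=0\}\cup\{x'=a'=z'=0\}$, and $ex'$, $ea'$, $ez'$ vanish on it.

The second center meets $\{e=0\}$ only in the chart $e=a$, in one point of each fiber $\PP^4$. In this chart $y$ can replace $x'$ as a coordinate, and it is one of the four coordinates that define the center. After the second blow-up, with exceptional divisor $\{\tilde e=0\}$, there are two cases. Either $F_i=e^2\tilde e$, with critical locus $\{e=0\}$. Or $F_i=(e\tilde e)(ey')$, with critical locus $\{e=0\}\cup\{\tilde e=y'=0\}$. In both cases $F_i$ lies in the square of the ideal of the critical locus. The fiber of the critical locus over a point of $\{t_i\}\times C_i$ is the blow-up of $\PP^4$ in a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
The variety $W$ is birational to a product of varieties of general type. We check Definition \ref{admissible}. Condition (iv) is part of Lemma \ref{charts}. Locally, $W$ has three unmodified factors $Y_j$, each of which contributes at least $2$ to the rank of the Hessian. This gives (iii).

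For (i), consider a connected component of $K$. It corresponds to a choice of components of $C_1,\ldots,C_4$, which we denote by the same letters. The group $\pi_1(T\times\prod C_j)$ is $\prod\pi_1(C_j)$. By van Kampen's theorem, attaching the piece over $t_i$ kills the $i$-th factor and adds no generators. So the components of $K$ are simply connected. By Lemma \ref{charts} and Smale's mapping theorem \cite{Smale}, the proper map $Z\to K$ induces isomorphisms on $\pi_0$ and $\pi_1$.

It remains to prove (ii). Since $C_i$ is a divisor in $V_i$, all centers in Construction \ref{W} map isomorphically onto their images in $W_0$. By the blow-up formula, $R\pi_*\Z$ is a direct sum of $\Z_{W_0}$ and of shifts of the constant sheaves on these images. The formation of $\Phi$ commutes with proper direct images. Hence $\HH(W,\omega)$ is a direct sum of shifts of groups
\begin{equation}\label{summand}
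\HH\Bigl(A\times\prod\nolimits_{j\in J}Y_j,\ \sum\nolimits_{j\in J}\omega_j\Bigr),
\end{equation}
where $A$ is $T$ or a component of $C_i$ or $V_i$, and $|J|\geq3$.

By Proposition \ref{fourfold} and the Thom--Sebastiani theorem \cite{ST}, the group \eqref{summand} is, up to a shift, the cohomology of a local system on $A\times\prod_{j\in J}C_j$ with stalk $\bigotimes_{j\in J}\Z[\zeta_{p_j}]$. On each component, some loop in $C_j$ acts as $\zeta_{p_j}$ on the $j$-th tensor factor. Translation along this loop is a homotopy from the identity to itself, so $\zeta_{p_j}$ acts trivially on the cohomology. As $\zeta_{p_j}-1$ divides $p_j$, the group \eqref{summand} is annihilated by $p_j$ for all $j\in J$. Both $2$ and $3$ occur among these primes. Thus \eqref{summand} vanishes.
\end{proof}

\section{Small perturbations}
In this section, $(W,\omega)$ is any admissible pair. We use $q\colon W\to\R^m$, $\tau$ and $\varphi_\theta$ from Section \ref{prelim}.

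\begin{theorem}\label{small}
Let $M:=W\times\Gamma_3^m\times T^m$, and let $\omega_M$ be the sum of $\omega$ and of the forms $du$ on the factors $\Gamma_3$. For every compact interval $I\subset\R$ there are smooth functions $P_k\colon M\times I\to\R$ with $P_k\to0$ such that
\[
\re(e^{-i\theta}\omega_M)+dP_k(\cdot,\theta)
\]
has no zeros on $M$, for all $k$ and all $\theta\in I$.
\end{theorem}

Fix a smooth non-decreasing function $\psi\colon\R\to[0,1]$ with $\psi^{-1}(0)=(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. On $\C^m=\R^{2m}$, consider
\[
G(z):=\re(z_1^3+\cdots+z_m^3),\qquad G^\flat(z):=\psi(|z|^2)\,G(z).
\]
The function $G$ models the zeros on $\Gamma_3^m$, and $G^\flat$ vanishes on the unit ball. We first use the factor $T^m$ to replace $G$ by $G^\flat$. We then use the unit ball to flatten $\varphi_\theta$.

\subsection{Flattening the cubic}
\begin{lemma}\label{cubic}
Let $B$ be a closed manifold of real dimension at least $4m$. There is a smooth function $\Psi(z,b)$ on $\R^{2m}\times B$, which is a real polynomial of degree at most two in $z$, with the following property. Let $U$ be a manifold, and let $k(x,z)$ be a smooth function on $U\times\R^{2m}$ with $d_zk=0$ for $|z|\geq2$. If $k+G^\flat$ has no critical points on $U\times\R^{2m}$, then $k+G+\Psi$ has no critical points on $U\times\R^{2m}\times B$.
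\end{lemma}
\begin{proof}
The function $h:=G^\flat-G$ has compact support. Choose $L>0$ with $\|\mathrm{Hess}\,h\|<2L$ everywhere. For $\epsilon=\pm1$, the map
\[
v_\epsilon(z):=z-\frac{\epsilon}{2L}\nabla h(z)
\]
is a diffeomorphism of $\R^{2m}$ which is the identity outside a compact set. Define a compactly supported function $h_\epsilon$ by
\[
h_\epsilon(v_\epsilon(z)):=h(z)-\epsilon L|v_\epsilon(z)-z|^2 .
\]
Differentiating gives $\nabla h_\epsilon(v_\epsilon(z))=\nabla h(z)$. Consider the function
\begin{equation}\label{penalty}
\epsilon L|v-z|^2+h_\epsilon(v).
\end{equation}
At $v=v_\epsilon(z')$, its $v$-gradient is $2\epsilon L(z'-z)$. So its only critical point in $v$ is $v=v_\epsilon(z)$. At this point its $z$-gradient is $\nabla h(z)$.

Choose a Morse function $\mu$ on $B$. As $\dim B\geq4m$, its critical points $b_j$ have disjoint coordinate neighborhoods in which
\[
\mu=\mu(b_j)+\epsilon_j|y|^2+Q_j(y'),\qquad y\in\R^{2m},\quad\epsilon_j=\pm1,
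\]
with $Q_j$ a non-degenerate quadratic form. Let $\chi_j$ be a cutoff function supported in this neighborhood and equal to $1$ on an open ball $B_j$ around $b_j$. For $R\gg1$ define
\[
\Psi(z,b):=LR^2\mu(b)+\sum\nolimits_j\chi_j(b)\Bigl(\epsilon_jL\bigl(|z|^2-2R\langle y,z\rangle\bigr)+h_{\epsilon_j}(Ry)\Bigr).
\]
We have
\[
|d_b\Psi-LR^2d\mu|\leq C(|z|^2+R|z|+R),\qquad|d_z\Psi|\leq C(|z|+R),
\]
with $C$ independent of $R$. By the first estimate, there is $c>0$ such that for large $R$ we have $d_b\Psi\neq0$ whenever $|z|\leq cR$ and $b\notin\bigcup B_j$. Since $|dG|$ is bounded below by a positive multiple of $|z|^2$, the second estimate gives $d_z(k+G+\Psi)\neq0$ for $|z|\geq cR$, if $R$ is large. Fix such an $R$ with $cR\geq2$. This choice does not depend on $k$.

A critical point $(x,z,b)$ of $k+G+\Psi$ thus has $b\in B_j$ for some $j$. There, $\Psi$ is the sum of a function of $y'$ and of \eqref{penalty} with $v=Ry$ and $\epsilon=\epsilon_j$. Hence $d_b\Psi=0$ implies $d_z\Psi=dh$, and $(x,z)$ is a critical point of $k+G+h=k+G^\flat$.
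\end{proof}

\subsection{Flattening the primitive}
Fix a cutoff function $\chi$ on $\R^m\times\R^m$ which is supported in the unit ball and equals $1$ on the ball of radius $1/2$. Choose a neighborhood $U$ of $Z$ such that \eqref{quadratic} and Lemma \ref{milnor} hold on a neighborhood of $\overline U$. Since $q|_Z=0$, we can also assume
\begin{equation}\label{eighth}
\bigl|\nabla_{u,v}\bigl(\chi(u,v)\langle v,q(x)\rangle\bigr)\bigr|\leq\tfrac18\qquad\text{for all }x\in U,\ (u,v)\in\R^m\times\R^m .
\end{equation}

\begin{lemma}\label{multiplier}
Let $\lambda>0$. There are smooth functions $r(x,z,\theta)$ on $U\times\R^{2m}\times I$, arbitrarily small in any given $C^n$-norm, such that $d_zr=0$ for $|z|\geq2$ and such that
\[
\lambda\varphi_\theta(x)+r(x,z,\theta)+G^\flat(z)
\]
has no critical points on $U\times\R^{2m}$, for every $\theta\in I$.
\end{lemma}
\begin{proof}
Replacing $F$ by $\lambda F$, we may assume $\lambda=1$. All estimates below are uniform in $\theta\in I$, and the $C^n$-estimates include derivatives in $\theta$. We drop $\theta$ from the notation. The function $r$ depends on three small parameters $\sigma,\rho,\varepsilon\in(0,1)$, which are chosen in this order.

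\emph{Step 1: saddles in the unit ball.} Add to $G$ a small multiple of $\re(z_1+\cdots+z_m)$, cut off inside the open unit ball. This gives a Morse function $G'$ whose critical points all have index $m$, since near them $G'$ is the real part of a holomorphic function. Put
\[
G_\sigma:=G^\flat+\sigma\bigl(1-\psi(|z|^2)\bigr)G'.
\]
On the unit ball, $G_\sigma=\sigma G'$. Outside it, $G_\sigma=w(|z|^2)G$ with $w>0$ and $w'\geq0$. At a critical point there, Euler's identity gives $(3w+2|z|^2w')G=0$. Then $G=0$ and $dG=0$, which is impossible. So $G_\sigma$ and $G'$ have the same critical points.

Choose disjoint charts in the unit ball around these points, with coordinates $b=(b',b'')\in\R^m\times\R^m$, $|b|<4$, such that $G'=\mathrm{const}+c\langle b',b''\rangle$ for some $c>0$. These charts do not depend on the parameters.

\emph{Step 2: a Lagrange multiplier.} Using \eqref{quadratic}, define for $u\in\R^m$
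\[
h_\rho(x,u):=-\bigl(1-\psi(|u|^2/\rho^2)\bigr)\sum a_{ij}(x)u_iu_j=\rho^2h_1(x,u/\rho).
\]
With $\psi_\rho:=\psi(\tau/\rho^2)$ we have
\begin{equation}\label{flat}
\varphi(x)+h_\rho(x,q(x))=\psi_\rho(x)\varphi(x).
\end{equation}
Consider the function
\[
Q(x,u,v):=\sigma c\,\bigl\langle v,\,u-\chi(u,v)q(x)\bigr\rangle+\chi(0,v)\,h_\rho(x,u).
\]
The $(u,v)$-gradient of the last term is $O(\rho)$. We take $\rho$ so small that it is at most $\sigma c/8$. By \eqref{eighth}, every critical point of $Q(x,\cdot,\cdot)$ then satisfies $|(u,v)|\leq1/4$. Near such a point,
\[
Q=\sigma c\langle v,u-q(x)\rangle+h_\rho(x,u).
\]
So the critical point has $u=q(x)$ and $\sigma cv=-\nabla_uh_\rho$. Consequently,
\begin{equation}\label{reduction}
d_{u,v}Q=0\quad\Longrightarrow\quad d_xQ=d\bigl(h_\rho(x,q(x))\bigr).
\end{equation}

\emph{Step 3: a change of variables.} Higher $u$-derivatives of $h_\rho$ are large. We remedy this by rescaling $u$. Let $\nu\colon\R\to[0,1]$ be smooth and non-decreasing, with $\nu=0$ on $(-\infty,2]$ and $\nu=1$ on $[3,\infty)$. Set
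\[
\Theta_\rho(b',b''):=\Bigl(\bigl(\rho+(1-\rho)\nu(|b|)\bigr)b',\ b''\Bigr).
\]
For fixed $b''$ this is a radial map in $b'$ with positive radial derivative. Hence $\Theta_\rho$ is a diffeomorphism. It is the identity for $|b|\geq3$, and each of its derivatives is bounded independently of $\rho$. Define
\[
\gamma(x,b):=Q(x,\Theta_\rho(b))-\sigma c\langle b',b''\rangle .
\]
The last term of $Q$ is supported in $\{|u|\leq\sqrt2\rho,\ |v|\leq1\}$. This set is the image under $\Theta_\rho$ of $\{|b'|\leq\sqrt2,\ |b''|\leq1\}$, on which $\Theta_\rho(b)=(\rho b',b'')$. So this term pulls back to $\rho^2\chi(0,b'')h_1(x,b')$. It follows that $\gamma$ is supported in $\{|b|\leq3\}$, and that it is $O(\sigma+\rho^2)$ in every $C^n$-norm. We place a copy of $\gamma$ in each chart from Step 1 and extend by zero. This gives a function $\gamma(x,z)$ on $U\times\R^{2m}$.

\emph{Step 4: conclusion.} Let $\varphi'$ be given by Proposition \ref{local} for $U'=\{\tau<\rho^2\}$, and put
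\[
r:=\sigma\bigl(1-\psi(|z|^2)\bigr)G'(z)+\gamma(x,z)+\varepsilon\bigl(1-\psi_\rho(x)\bigr)\varphi'(x).
\]
Choosing first $\sigma$, then $\rho$, and finally $\varepsilon$, we can make $r$ as small as we like. Clearly $d_zr=0$ for $|z|\geq2$. We have
\[
\varphi+r+G^\flat=\varphi+\varepsilon(1-\psi_\rho)\varphi'+G_\sigma+\gamma .
\]
Suppose that $(x,z)$ is a critical point. By Step 1, $z$ lies in one of the charts, where $G_\sigma+\gamma=\mathrm{const}+Q(x,\Theta_\rho(b))$. By \eqref{reduction} and \eqref{flat}, $x$ is a critical point of
\[
\psi_\rho\varphi+\varepsilon(1-\psi_\rho)\varphi'.
\]
On $\{\tau<\rho^2\}$ this function is $\varepsilon\varphi'$, which has no critical points. On a neighborhood of $\{\tau\geq\rho^2\}$ it is $(\varepsilon+(1-\varepsilon)\psi_\rho)\varphi$, which has no critical points by Lemma \ref{milnor}(ii). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
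Near each of its finitely many zeros, the form on $\Gamma_3^m$ is $d(w_1^3+\cdots+w_m^3)$ on a coordinate ball $\Delta$. We take these balls disjoint. Put $z:=e^{-i\theta/3}w$. On $U\times\Delta\times T^m$ we then have
\[
\re(e^{-i\theta}\omega_M)=d\bigl(\varphi_\theta(x)+G(z)\bigr).
\]
Let $\Psi$ be given by Lemma \ref{cubic} for $B=T^m$. For $s>0$, let $r$ be given by Lemma \ref{multiplier} for $\lambda=s^{-3}$, and define
\[
P:=s^3\Psi(z/s,b)+s^3r(x,z/s,\theta).
\]
As $G$ is homogeneous of degree three,
\[
\varphi_\theta+G+P=s^3\bigl(s^{-3}\varphi_\theta+r+G+\Psi\bigr)(x,z/s,b).
\]
By the two lemmas, this function has no critical points.

Since $\Psi$ has degree at most two in $z$, the first term of $P$ tends to zero as $s\to0$. For each $s$ we can make the second term as small as we like. We thus obtain a sequence of such functions $P$ tending to zero. Multiply them by a fixed cutoff function which is supported in the union of the sets $U\times\Delta\times T^m$ and equals $1$ near $Z(\omega_M)$. Away from $Z(\omega_M)$, the forms $\re(e^{-i\theta}\omega_M)$ are uniformly bounded below. So all but finitely many terms of the resulting sequence have the required property.
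\end{proof}

\section{Proof of the main results}
\subsection{Submersions}
A map $X\to E$ with differential $\alpha$ is a submersion if and only if $\re(e^{-i\theta}\alpha)$ has no zeros for every $\theta$. The next lemma turns the family of real perturbations in Theorem \ref{small} into one complex perturbation.

\begin{lemma}\label{envelope}
Let $(M,\omega_M)$ be as in Theorem \ref{small}. There is $\theta_0>0$ with the following property. For every $\theta_*\in\R$ there are smooth functions $R_k\colon M\times T\to\C$ with $R_k\to0$ such that $\re\bigl(e^{-i\theta}(\omega_M+dR_k)\bigr)$ has no zeros whenever $|\theta-\theta_*|\leq\theta_0$.
\end{lemma}
\begin{proof}
Choose a smooth function $\mu=\mu'+i\mu''\colon T\to\C$ such that $\mu'$ is a Morse function and $d\mu''\neq0$ at its critical points. By the implicit function theorem, there is $\theta_0\in(0,1)$ such that $\mu_\theta:=\re(e^{-i\theta}\mu)$ is a Morse function for $|\theta|\leq\theta_0$, and such that its critical points $b_j(\theta)$ trace out disjoint embedded arcs. Choose a smooth function $\vartheta\colon T\to[-1,1]$ with $\vartheta(b_j(\theta))=\theta$ for all $j$ and all $|\theta|\leq\theta_0$.

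Multiplying $\omega$ by $e^{-i\theta_*}$, we may assume $\theta_*=0$. Let $P$ be one of the functions in Theorem \ref{small} for $I=[-2,2]$, and denote its $\theta$-derivatives by dots. Define
\[
S(x,b):=e^{i\vartheta(b)}\bigl(P+i\dot P\bigr)(x,\vartheta(b)).
\]
A direct computation gives
\[
d_b\re(e^{-i\theta}S)=-\sin(\vartheta-\theta)\,(P+\ddot P)\,d\vartheta ,
\]
and this vanishes at $b=b_j(\theta)$.

Let $\kappa>0$, take $P$ very small compared to $\kappa$, and put $R:=\kappa\mu+S$. For all $x\in M$ and $|\theta|\leq\theta_0$, the function $\kappa^{-1}\re(e^{-i\theta}R(x,\cdot))$ is $C^2$-close to $\mu_\theta$. So it has the same number of critical points as $\mu_\theta$. These are therefore exactly the points $b_j(\theta)$. At $(x,b_j(\theta))$, the component of $\re(e^{-i\theta}(\omega_M+dR))$ along $M$ is
\[
\re(e^{-i\theta}\omega_M)+dP(\cdot,\theta)\neq0 .
\]
Letting $\kappa\to0$ gives the sequence $R_k$.
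\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W$ be given by Theorem \ref{existence}, and form $M$ as in Theorem \ref{small}. Then $\omega_M=f_M^*du$, where $f_M\colon M\to E$ is the sum of $f_W$ and of the covers $\Gamma_3\to E$. Choose an integer $n\geq\pi/\theta_0$. Set
\[
X':=(M\times T)^n,
\]
and let $f'\colon X'\to E$ be the sum of the $n$ copies of $f_M$. On the $l$-th factor, let $R_{k,l}$ be given by Lemma \ref{envelope} for $\theta_*=l\pi/n$. Define
\[
f'_k:=f'+\sum\nolimits_{l=1}^nR_{k,l}\colon X'\longrightarrow\C/\Lambda .
\]
Every $\theta$ lies within $\theta_0$ of some $l\pi/n$ modulo $\pi$. For this $l$, the component of $\re(e^{-i\theta}df'_k)$ along the $l$-th factor has no zeros. Hence $f'_k$ is a submersion, and $f'_k\to f'$.

For use in Theorem \ref{harmonic}, we add one more factor. Put
\[
X:=X'\times\Gamma_2,
\]
and let $f$ and $f_k$ be the sums of the cover $\Gamma_2\to E$ with $f'$ and $f'_k$, respectively. The variety $X$ is a product of smooth projective varieties of general type. The maps $f_k$ are submersions, and $f_k\to f$.

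Finally, multiply the function $\sum_lR_{k,l}$ by a fixed cutoff function which equals $1$ near the critical locus of $f$ and is supported in the given neighborhood. For large $k$ the resulting map is still a submersion, because $f$ is one away from its critical locus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Take the $g$-fold product $X^g\to E^g$. The variety $X^g$ is of general type. So it has a good minimal model \cite{BCHM}, and the general fiber of its Iitaka fibration is a point.
\end{proof}

\subsection{Harmonic forms}
\begin{proof}[Proof of Theorem \ref{harmonic}]
We use $X=X'\times\Gamma_2$ and the maps $f_k$ before the final cutoff. The class $\beta$ is represented by $\alpha:=\re(c\,df)$ for some $c\in\C^*$. This form is $\g$-harmonic, since $\g$ is K\"ahler. The closed forms $\alpha_k:=\re(c\,df_k)$ represent $\beta$, have no zeros, and converge to $\alpha$. Their components along $\Gamma_2$ equal that of $\alpha$. We take divergences, norms and dual vector fields with respect to $\g$. Then
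\[
e_k:=\dv\alpha_k^\sharp\longrightarrow0 .
\]
We claim that there are symmetric contravariant 2-tensors $S_k\to0$ with
\begin{equation}\label{divergence}
\dv\bigl(\alpha_k^\sharp+S_k\alpha_k\bigr)=0 .
\end{equation}

Let $\Sigma\subset\Gamma_2$ be the set of ramification points. On a disc $\Delta$ around a point of $\Sigma$, choose a coordinate $\xi+i\eta$ such that $c\,du=d\bigl((\xi+i\eta)^2\bigr)$. On $X'\times\Delta$ we have $\alpha_k(\partial_\xi)=2\xi$. Write $\vol_\g=J\,d\xi\wedge d\eta\wedge\vol'$ with a volume form $\vol'$ on $X'$, and set
\[
a_k(x',\xi,\eta):=-\frac1{2J}\int_0^1(Je_k)(x',t\xi,\eta)\,dt .
\]
Then $a_k\to0$, and
\[
\dv\bigl((a_k\,\partial_\xi\otimes\partial_\xi)\alpha_k\bigr)=J^{-1}\partial_\xi(2J\xi a_k)=-e_k .
\]
Multiply the tensors $a_k\,\partial_\xi\otimes\partial_\xi$ by fixed cutoff functions on the discs that equal $1$ near $\Sigma$, and let $S'_k$ be their sum. The functions $e'_k:=\dv(\alpha_k^\sharp+S'_k\alpha_k)$ tend to zero and have integral zero. They are supported in a fixed compact subset of the connected manifold $X^\circ:=X'\times(\Gamma_2\setminus\Sigma)$.

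The Poincar\'e lemma with compact supports gives vector fields $v_k$ with $\dv v_k=-e'_k$, supported in a fixed compact subset of $X^\circ$. Its usual proof is linear and continuous in $e'_k$, so we may assume $v_k\to0$. On this compact set, $|\alpha_k|$ is bounded below independently of $k$, because of its component along $\Gamma_2$. Hence
\[
S''_k:=\frac{v_k\otimes\alpha_k^\sharp+\alpha_k^\sharp\otimes v_k}{|\alpha_k|^2}-\frac{\alpha_k(v_k)}{|\alpha_k|^4}\,\alpha_k^\sharp\otimes\alpha_k^\sharp
\]
tends to zero. It satisfies $S''_k\alpha_k=v_k$. Thus $S_k:=S'_k+S''_k$ solves \eqref{divergence}.

For large $k$, the tensor $\g^{-1}+S_k$ is positive definite. As $\dim_\R X>2$, there is a unique metric $\g_k$ conformal to its inverse such that
\[
\g_k^{-1}\otimes\vol_{\g_k}=(\g^{-1}+S_k)\otimes\vol_\g .
\]
We have $\g_k\to\g$, and \eqref{divergence} says that $\alpha_k$ is coclosed for $\g_k$. So $\alpha_k$ is the $\g_k$-harmonic representative of $\beta$, and it has no zeros.
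\end{proof}

\end{document}
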